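# The Gaussian Brunn–Minkowski inequality without convexity or symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gaussian measure on $\mathbb R^n$ satisfies the Brunn–Minkowski inequality with the optimal exponent $1/n$ for arbitrary Borel sets, provided that the set of smaller measure does not gain measure under translation. Consequently $A\mapsto\sup_z\gamma(A+z)$ satisfies the classical Brunn–Minkowski inequality with no hypothesis on the sets. The proof couples two stochastic localization processes that run on different clocks. We also obtain a Gaussian Borell–Brascamp–Lieb inequality. For convex sets we find the best dimension-independent form of the inequality and extend the exponent $1/n$ to all log-concave measures.

## 1. Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. Gardner and Zvavitch [11] studied the inequality
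$$
\gamma\big((1-\lambda)A+\lambda B\big)^{1/n}\ \ge\ (1-\lambda)\gamma(A)^{1/n}+\lambda\gamma(B)^{1/n},\qquad 0<\lambda<1. \tag{BM}
$$
It fails if one set is moved far away, so a condition on position is needed. They asked whether it suffices that both sets be convex and contain the origin.

### Previous results

* **Convex sets containing the origin.** Nayar and Tkocz [21] disproved (BM) in this class. Kolesnikov and Livshyts [14] proved it with exponent $1/(2n)$. Yang [24] found the best exponent,
$$1-\tfrac{2}{n-1}\,\Gamma(\tfrac n2)^2/\Gamma(\tfrac{n-1}2)^2\sim \tfrac1{2n}.$$
* **Symmetric convex sets.** Eskenazis and Moschidis [10] proved (BM), and Aishwarya and Li [1] gave entropic and functional forms. Cordero-Erausquin and Rotem [6] treated rotation-invariant log-concave measures. The case of all even log-concave measures follows, by [18, 23], from the logarithmic Brunn–Minkowski inequality in the preprint [22]. Liu, Sun and Xiong [16] extended the logarithmic inequality for volume to centered bodies.
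* **Centered convex sets.** Milman, Nakamura and Tsuji [20] and Ammari [3] obtained Gaussian inequalities of Brunn–Minkowski type with sharp constants.
* **Non-convex sets.** Aishwarya and Rotem [2] obtained the exponent $1/(2n)$ for star bodies. Ammari [3] has barycenter-corrected inequalities for measurable sets whose Minkowski combination is convex.

The classical Brunn–Minkowski inequality holds for all Borel sets. We show that the same is true in Gauss space once the sets are correctly placed.

### Main results

Call a Borel set $A$ *maximal* if $\gamma(A+z)\le\gamma(A)$ for all $z\in\mathbb R^n$. Every bounded Borel set has a maximal translate. Call $A$ *centered* if $\gamma(A)>0$ and $\int_Ax\,d\gamma=0$. A centered convex set is maximal, because $z\mapsto\gamma(A+z)$ is then log-concave with a critical point at $0$. Put
$$\gamma^*(A)=\sup_z\gamma(A+z).$$
Minkowski sums of Borel sets are analytic, hence universally measurable.

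**Theorem A.** *Let $A,B\subset\mathbb R^n$ be nonempty Borel sets and let $0<\lambda<1$.*

1. *If $0<\gamma(A)\le\gamma(B)$ and $A$ is maximal, then* (BM) *holds. It is strict unless $\gamma(A\triangle B)=0$.*
2. *Without any assumption,*
$$\gamma^*\big((1-\lambda)A+\lambda B\big)^{1/n}\ge(1-\lambda)\gamma^*(A)^{1/n}+\lambda\gamma^*(B)^{1/n}.$$

Small balls show that the exponent is optimal. Part 1 assumes nothing about the shape or position of $B$, and it contains the theorem of [10]. Part 2, applied to $\varepsilon A$ and $\varepsilon B$ with $\varepsilon\to0$, gives the classical inequality.

The hypothesis in part 1 cannot be replaced by symmetry of both sets, or by maximality of the larger one. To see this, let $B$ be the unit ball and let $A$ be a distant pair of antipodal unit balls.

Theorem A follows from an entropy inequality. Let $D(X)$ be the relative entropy of the law of $X$ with respect to $\gamma$. Call a law *regular* if its density with respect to $\gamma$ is at most $Ce^{C|x|}$ for some $C$. Write
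$$d(p,\lambda)=p\log\frac p\lambda+(1-p)\log\frac{1-p}{1-\lambda}.$$

**Theorem B.** *Let $X_0,X_1$ have regular laws, and suppose that*
$$\mathbb E\,e^{\langle z,X_0\rangle}\le e^{|z|^2/2}\qquad\text{for all }z\in\mathbb R^n.\tag{1}$$
*If $0<\lambda\le p<1$, there is a coupling of $X_0$ and $X_1$ such that*
$$D\big((1-\lambda)X_0+\lambda X_1\big)\le(1-p)D(X_0)+pD(X_1)+n\,d(p,\lambda).$$
*The inequality is strict unless $p=\lambda$ and the two laws coincide.*

For a function $f\ge0$ put $\gamma^*(f)=\sup_z\int f(x+z)\,d\gamma(x)$.

**Corollary C.** *Let $s>0$, $\alpha=s/(1+ns)$ and $0<\lambda<1$. Let $f,g,h\ge0$ be Borel functions with $\gamma^*(f),\gamma^*(g)>0$. Suppose that*
$$h((1-\lambda)x+\lambda y)^s\ge(1-\lambda)f(x)^s+\lambda g(y)^s\quad\text{whenever } f(x)g(y)>0.$$
*Then $\gamma^*(h)^\alpha\ge(1-\lambda)\gamma^*(f)^\alpha+\lambda\gamma^*(g)^\alpha$.*

### Two complements for convex sets

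For $\gamma(K)>0$, define $\rho(K)\in(0,1]$ by
$$\gamma(K)^{1/n}=\rho\, e^{(1-\rho^2)/2}.$$

**Theorem D.** *For centered convex sets $K,L\subset\mathbb R^n$ and $0<\lambda<1$,*
$$\rho\big((1-\lambda)K+\lambda L\big)\ge(1-\lambda)\rho(K)+\lambda\rho(L).$$

This strengthens (BM), since $\rho e^{(1-\rho^2)/2}$ is increasing and concave on $[0,1]$. For $0<r\le1$, the centered ball of radius $r\sqrt n$ has $\rho\to r$ as $n\to\infty$. So Theorem D gives the best continuous lower bound for $\gamma((1-\lambda)K+\lambda L)^{1/n}$ in terms of $\gamma(K)^{1/n}$ and $\gamma(L)^{1/n}$ that holds in every dimension. This solves the dimension-independent version of the extremal problem studied by Livshyts [17]. It does not settle her conjecture in a fixed dimension. Theorem D may also be accessible by the Gaussian saturation method of [3, 20]; our proof is different.

**Theorem E.** *Let $\mu$ be a probability measure on $\mathbb R^n$ with a log-concave density, and let $0<\lambda<1$. Let $K,L$ be convex bodies of positive measure, with $\mu$-barycenters $b_K,b_L$. Put*
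$$S=(1-\lambda)\mu(K)^{1/n}+\lambda\mu(L)^{1/n},\qquad p=\lambda\mu(L)^{1/n}/S.$$
*Then*
$$\mu\big((1-\lambda)K+\lambda L+(p-\lambda)(b_L-b_K)\big)^{1/n}\ge S.$$
*In particular, no translation is needed if $b_K=b_L$, and $K\mapsto\sup_z\mu(K+z)^{1/n}$ is concave on convex bodies.*

Theorem E is a short deduction from the preprint [16]. The other results use neither [16] nor [22].

### Method and notation

Entropy was introduced into this problem in [1, 2]. Driving two Föllmer processes by one Brownian motion goes back to Borell [4] and Lehec [15], and we use the martingale form of Eldan and Mikulincer [9]. With a common clock, that coupling gives log-concavity. Two ingredients are new here: a nonlinear change of clock that produces the exponent $1/n$, and the use of maximality, through Lemma 3, to control the error this change creates.

We write $\lambda_0=1-\lambda$, $\lambda_1=\lambda$, $p_0=1-p$ and $p_1=p$. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm. By Jensen's inequality, for $y_0,y_1>0$,
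$$\log(\lambda_0y_0+\lambda_1y_1)\ge p_0\log y_0+p_1\log y_1-d(p,\lambda).\tag{2}$$
Equality holds for $p=\lambda_1y_1/(\lambda_0y_0+\lambda_1y_1)$, and this $p$ is at least $\lambda$ when $y_1\ge y_0$. We also use the Gibbs inequality
$$\log\int h\,d\gamma\ge\mathbb E\log h(Z)-D(Z).\tag{3}$$

## 2. Martingales and entropy

We recall stochastic localization [8]. For the description below, see [7, 13].

Let $X$ have mean zero and a regular law $\nu$. Let $\nu_{u,\theta}$ be the probability measure proportional to $e^{\langle\theta,x\rangle-u|x|^2/2}\,\nu(dx)$, and let $a(u,\theta)$ be its mean. Given a standard Brownian motion $W$, the equation
$$d\theta_u=a(u,\theta_u)\,du+dW_u,\qquad\theta_0=0,$$
has a unique strong solution on $[0,\infty)$. The solution has the law of $(uX+B_u)_{u\ge0}$, where $B$ is a Brownian motion independent of $X$. In that realization, $\nu_{u,\theta_u}$ is the conditional law of $X$ given the path up to time $u$.

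Let $a_u$ and $\Gamma_u$ be the mean and covariance matrix of $\nu_{u,\theta_u}$. Then
$$da_u=\Gamma_u\,dW_u,\qquad d\Gamma_u=d(\text{local martingale})-\Gamma_u^2\,du,\tag{4}$$
and $a_\infty=\int_0^\infty\Gamma_u\,dW_u$ has law $\nu$. By the Itô isometry,
$$M(u):=\mathbb E\operatorname{tr}\Gamma_u=\mathbb E|a_\infty-a_u|^2=\int_u^\infty\mathbb E|\Gamma_v|^2\,dv.\tag{5}$$

For a progressively measurable matrix process $H$, put
$$J(H)=\int_0^\infty(1+u)\,\mathbb E\Big|H_u-\frac{I}{1+u}\Big|^2du.$$
If $\int_0^\infty\mathbb E|H_u|^2du<\infty$, expanding the square gives
$$J(H)=\lim_{U\to\infty}\Big\{\int_0^U\big[(1+u)\mathbb E|H_u|^2-2\,\mathbb E\operatorname{tr}H_u\big]du+n\log(1+U)\Big\}.\tag{6}$$

The next lemma is the entropy formula of [9, 15], written in the time variable $u$.

**Lemma 1.** *If $J(H)<\infty$, then $2D\big(\int_0^\infty H\,dW\big)\le J(H)$. Moreover, $2D(X)=J(\Gamma)$.*

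*Proof.* We use the following result of Föllmer; see [15]. If $\beta$ is a Brownian motion and $v$ is an adapted drift, then
$$2D\Big(\beta_1+\int_0^1v\,dt\Big)\le\int_0^1\mathbb E|v|^2dt.$$
Equality holds if $\beta_t+\int_0^tv$ is distributed as $tX$ plus an independent standard Brownian bridge, and $v$ is adapted to this process.

Set
$$t=\frac u{1+u},\qquad \beta_t=\int_0^u\frac{dW_s}{1+s},\qquad v_u=\int_0^u\big((1+s)H_s-I\big)dW_s.$$
Then $\beta$ is a Brownian motion on $[0,1]$, and Fubini's theorem gives $\int_0^1\mathbb E|v|^2dt=J(H)$. The product rule gives
$$\beta_t+\int_0^u\frac{v_s\,ds}{(1+s)^2}=\int_0^uH\,dW-\frac{v_u}{1+u}.$$
The last term tends to $0$ in $L^2$, since $\mathbb E|v_u|^2\le(1+u)J(H)$. This proves the inequality.

For $H=\Gamma$ we have $v_u=(1+u)a_u-\theta_u$, so the displayed process is $\theta_u/(1+u)$. It has the law of $tX+(1-t)B_{t/(1-t)}$, and $v_u$ is a function of $u$ and $\theta_u$. This is the equality case. ∎

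**Lemma 2.** *As $V\to\infty$ we have $VM(V)\to n$ and*
$$M(0)-n+n\log V-\int_0^VM(v)\,dv\ \longrightarrow\ 2D(X).$$

*Proof.* Let $e(u)=\mathbb E|\Gamma_u-I/(1+u)|^2$. By (5),
$$\frac d{du}\big[(1+u)^2M(u)-n(1+u)\big]=-(1+u)^2e(u)\quad\text{a.e.}$$
Integrate over $[0,V]$ and divide by $1+V$. Since $\int_0^\infty(1+u)e(u)\,du=2D(X)<\infty$, dominated convergence gives $(1+V)M(V)\to n$. For the second claim, take $H=\Gamma$ in (6), substitute $\mathbb E|\Gamma_u|^2=-M'(u)$, and integrate by parts. ∎

The following lemma is where hypothesis (1) does its work. It says that the variance of $X$ cannot be resolved too early.

**Lemma 3.** *Suppose that $X$ satisfies* (1). *Let $G\in C^1[0,\infty)$ be convex and decrease to $0$. Then*
$$\int_0^\infty G(v)M(v)\,dv\ge G(1)\,M(0).$$

*Proof.* Put $S(v)=\int_0^vM$. The identity between mutual information and mean square error [12] states that
$$\mathbb E\,D(\nu_{v,\theta_v}\,\|\,\nu)=\tfrac12S(v).$$
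By the Gibbs inequality and (1), for every $z$,
$$D(\nu_{v,\theta_v}\,\|\,\nu)\ge\langle z,a_v\rangle-|z|^2/2.$$
Taking $z=a_v$ gives
$$S(v)\ge\mathbb E|a_v|^2=M(0)-S'(v).$$
Hence $S(v)\ge(1-e^{-v})M(0)$. By Tonelli's theorem and Jensen's inequality,
$$\int_0^\infty GM\,dv=\int_0^\infty(-G')S\,dv\ge M(0)\int_0^\infty G(v)e^{-v}dv\ge M(0)\,G(1).\qquad∎$$

## 3. Proof of Theorem B

Condition (1) forces $\mathbb EX_0=0$. We have $D(X)=D(X-\mathbb EX)+|\mathbb EX|^2/2$, and regularity is preserved by translation. Centering $X_1$ therefore lowers the left side of the desired inequality by $\lambda^2|\mathbb EX_1|^2/2$ and the right side by $p|\mathbb EX_1|^2/2$. Since $\lambda^2<p$, we may assume $\mathbb EX_1=0$. A nonzero mean makes the inequality strict.

### Step 1. The clocks

Put $b=p/\lambda\ge1$ and $\delta=b^2-1$. For $u\ge0$ write $w=1+u$, and define
$$\psi_0(u)=\frac{w(w+\delta)}{p_0w+\delta},\qquad\psi_1(u)=\frac{w+\delta}{p_1},\qquad\tau_i(u)=\lambda_i^2\int_0^u\psi_i'(s)^2\,ds.$$
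Direct computation gives
$$\frac1{\psi_0}+\frac1{\psi_1}=\frac1{1+u},\tag{7}$$
$$\frac1{\psi_1'}=p_1,\qquad\frac1{\psi_0'}=p_0+\frac{p_1\delta^2}{R(w)},\qquad\text{where }R(w)=p_0w^2+2\delta w+\delta^2.\tag{8}$$
Using $\lambda_0b=b-p_1$ and $p_0+\delta=b^2-p_1$, we also find
$$\lambda_1^2\psi_1(0)=p_1,\qquad\lambda_0^2\psi_0(0)=p_0+\eta,\qquad\text{where }\eta=\frac{p_1(b-1)^2}{p_0+\delta}.\tag{9}$$
Each $\tau_i$ is a smooth increasing bijection of $[0,\infty)$. As $u\to\infty$,
$$\psi_i(u)/u\to1/p_i,\qquad\tau_i(u)/u\to(\lambda_i/p_i)^2.\tag{10}$$
Define $G$ on $[0,\infty)$ by
$$G(\tau_0(u))=\frac{p_1\delta^2}{R(1+u)}.$$

**Lemma 4.** *If $b>1$, then $G$ is convex, decreases strictly to $0$, and satisfies $G(1)>\eta$.*

*Proof.* The quadratic $R$ has two negative real roots, so $1/R$ is convex and strictly decreasing on $[1,\infty)$. By (8), $\psi_0'$ is increasing. Thus $\tau_0$ is convex and $\tau_0^{-1}$ is concave. The first two claims follow.

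Since $R(1+b)=(b+1)^2(p_0+\delta)$, we have $G(\tau_0(b))=\eta$. It remains to show that $\tau_0(b)>1$. Now
$$\lambda_0\psi_0(b)=b+1,\qquad\lambda_0\psi_0(0)=\frac{b(b-p_1)}{b^2-p_1}\le1.$$
By the Cauchy–Schwarz inequality,
$$\tau_0(b)\ge\frac{\big(\lambda_0\psi_0(b)-\lambda_0\psi_0(0)\big)^2}{b}\ge b>1.\qquad∎$$

### Step 2. The coupling

Let $W$ be a standard Brownian motion. The formula
$$W^i_{\tau_i(u)}=\int_0^u\sqrt{\tau_i'(s)}\,dW_s$$
defines standard Brownian motions $W^0$ and $W^1$. Run the localization of the law of $X_i$ with $W^i$. Let $\Gamma^i$ be its covariance process, and let $M_i$ be the function (5).

The process $H^i_u=\lambda_i\psi_i'(u)\,\Gamma^i_{\tau_i(u)}$ is adapted to $W$, and
$$X_i=\int_0^\infty\Gamma^i_v\,dW^i_v=\int_0^\infty H^i_u\,dW_u$$
has the required law. This is our coupling. With $H=\lambda_0H^0+\lambda_1H^1$, we have
$$Z:=\lambda_0X_0+\lambda_1X_1=\int_0^\infty H\,dW.$$

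### Step 3. The entropy of $Z$

Put $m_i=M_i\circ\tau_i$. By (5),
$$\mathbb E|H^i_u|^2=-m_i'(u),\qquad\mathbb E\operatorname{tr}H^i_u=\lambda_i\psi_i'(u)m_i(u).$$
By (7) and the Cauchy–Schwarz inequality,
$$(1+u)|H|^2\le\lambda_0^2\psi_0|H^0|^2+\lambda_1^2\psi_1|H^1|^2.$$
Integrating by parts, we obtain
$$
\int_0^U\big[(1+u)\mathbb E|H|^2-2\,\mathbb E\operatorname{tr}H\big]du
\le\sum_{i=0}^1\lambda_i^2\Big[\psi_i(0)M_i(0)-\psi_i(U)m_i(U)-\int_0^U\psi_i'm_i\,du\Big].
$$
We treat the three terms in the bracket in turn.

* The first is given by (9).
* By (10) and Lemma 2, $\lambda_i^2\psi_i(U)m_i(U)\to np_i$.
* In the third, substitute $v=\tau_i(u)$. Then $\lambda_i^2\psi_i'\,du=dv/\psi_i'$. By (8), this is $p_1\,dv$ for $i=1$ and $(p_0+G(v))\,dv$ for $i=0$.

The expression in braces in (6) is therefore at most
$$
\begin{aligned}
&\sum_ip_i\Big[M_i(0)-n+n\log\tau_i(U)-\int_0^{\tau_i(U)}M_i\,dv\Big]+n\sum_ip_i\log\frac{1+U}{\tau_i(U)}\\
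&\qquad+\eta M_0(0)-\int_0^{\tau_0(U)}GM_0\,dv+o(1).
\end{aligned}
$$
Let $U\to\infty$. Lemmas 1 and 2, together with (10), give
$$2D(Z)\le J(H)\le2p_0D(X_0)+2p_1D(X_1)+2n\,d(p,\lambda)+\Big[\eta M_0(0)-\int_0^\infty GM_0\,dv\Big].$$

If $p>\lambda$, Lemmas 3 and 4 show that the last bracket is at most $(\eta-G(1))M_0(0)$, which is negative. This proves the strict inequality.

If $p=\lambda$, then $\tau_i(u)=u$ and $H^i=\Gamma^i$. In that case
$$J(H)=\lambda_0J(\Gamma^0)+\lambda_1J(\Gamma^1)-\lambda_0\lambda_1\int_0^\infty(1+u)\,\mathbb E|\Gamma^0_u-\Gamma^1_u|^2du.$$
This gives the inequality, and it is strict unless $X_0=X_1$ almost surely. ∎

## 4. Sets and functions

For every Borel function $f\ge0$,
$$\int f(x+z)\,d\gamma(x)=e^{-|z|^2/2}\int f(x)e^{\langle z,x\rangle}d\gamma(x).\tag{11}$$
So the probability measure proportional to $f\,d\gamma$ satisfies (1) exactly when $\gamma^*(f)=\int f\,d\gamma$.

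**Proof of Theorem A.** For part 1, let $X_0$ and $X_1$ have the laws of $\gamma$ conditioned on $A$ and on $B$. These laws are regular, and
$$D(X_0)=-\log\gamma(A),\qquad D(X_1)=-\log\gamma(B).$$
By (11), $X_0$ satisfies (1).

Choose the $p$ that gives equality in (2) for $y_0=\gamma(A)^{1/n}$ and $y_1=\gamma(B)^{1/n}$. Then $p\ge\lambda$, so Theorem B applies. The vector $Z=\lambda_0X_0+\lambda_1X_1$ lies in $\lambda_0A+\lambda_1B$ almost surely. Hence, by (3),
$$
\begin{aligned}
\log\gamma(\lambda_0A+\lambda_1B)\ge-D(Z)&\ge n\big[p_0\log y_0+p_1\log y_1-d(p,\lambda)\big]\\
&=n\log(\lambda_0y_0+\lambda_1y_1).
\end{aligned}
$$
Equality forces the two laws to coincide, that is, $\gamma(A\triangle B)=0$.

For part 2, suppose first that $\gamma(A)=0$. The sum contains a translate of $\lambda B$, and a change of variables gives $\gamma^*(\lambda B)\ge\lambda^n\gamma^*(B)$. The case $\gamma(B)=0$ is the same.

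Otherwise, since $\gamma^*$ is continuous along increasing unions, we may assume that both sets are bounded and have positive measure. Translate each to a maximal position, and apply part 1 with the set of smaller measure in the role of $A$. ∎

**Proof of Corollary C.** By truncation and monotone convergence, we may assume that $f$ and $g$ are bounded with bounded support. Translate them, and $h$ accordingly, so that
$$F_0:=\int f\,d\gamma=\gamma^*(f),\qquad F_1:=\int g\,d\gamma=\gamma^*(g).$$
By symmetry, assume $F_0\le F_1$.

Let $X_0$ and $X_1$ have the laws $f\,d\gamma/F_0$ and $g\,d\gamma/F_1$. For $p\ge\lambda$, couple them by Theorem B. By (2),
$$\log h(Z)\ge p_0\log f(X_0)+p_1\log g(X_1)-d(p,\lambda)/s.$$
We have $\mathbb E\log f(X_0)-D(X_0)=\log F_0$, and likewise for $g$. So (3) gives
$$\log\int h\,d\gamma\ge p_0\log F_0+p_1\log F_1-(n+1/s)\,d(p,\lambda).$$
Multiply by $\alpha=(n+1/s)^{-1}$, and choose the $p$ that gives equality in (2) for $y_i=F_i^\alpha$. ∎

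## 5. Proof of Theorem D

Put $k(\rho)=(\rho^2-1)/2-\log\rho$, so that $\gamma(K)=e^{-nk(\rho(K))}$.

**Lemma 5.** *For each compact interval $T\subset(0,1)$ there is $\varepsilon_0>0$ with the following property. Let $X_0,X_1$ have mean zero and regular laws, and suppose that the density of $X_0$ with respect to $\gamma$ is log-concave. If $D(X_i)=nk(\rho_i)$ with $\rho_i\in T$ and $|\rho_0-\rho_1|<\varepsilon_0$, then some coupling satisfies*
$$D\Big(\frac{X_0+X_1}2\Big)\le nk\Big(\frac{\rho_0+\rho_1}2\Big).$$

*Proof.* **Step 1: rescaling.** Fix a Brownian motion $W$. For $0<\rho<1$, let $W^\rho_u=W_{\rho^2u}/\rho$. Write an integrand for $W^\rho$ as
$$H_u=\rho^2\Big(\frac I{1+t}+N_t\Big),\qquad t=\rho^2u.$$
Then
$$\int_0^\infty H\,dW^\rho=\rho\int_0^\infty\Big(\frac I{1+t}+N_t\Big)dW_t.$$
Moreover, $J(H)$ is finite exactly when $\int(1+t)\mathbb E|N_t|^2dt$ is finite. In that case, expanding the square gives
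$$\frac{J(H)-2nk(\rho)}{1-\rho^2}=\int_0^\infty\mathbb E\Big[\frac{\rho|N_t|^2}{f_t(\rho)}-\frac{2\operatorname{tr}N_t}{1+t}\Big]dt,\qquad f_t(\rho)=\frac{\rho(1-\rho^2)}{t+\rho^2}.\tag{12}$$

Localize $X_i$ using $W^{\rho_i}$, and let $N^i$ correspond to its covariance process $\Gamma^i$. By Lemma 1, the integral in (12) vanishes for $(\rho_i,N^i)$. The midpoint $(X_0+X_1)/2$ corresponds to
$$\rho=\frac{\rho_0+\rho_1}2,\qquad\rho N=\frac{\rho_0N^0+\rho_1N^1}2.$$
After multiplying (12) by $\rho$, the trace term is linear in $\rho N$. By Lemma 1, it therefore suffices to show that
$$\int_0^\infty\frac{\mathbb E|\rho N_t|^2}{f_t(\rho)}dt\le\frac12\sum_i\int_0^\infty\frac{\mathbb E|\rho_iN^i_t|^2}{f_t(\rho_i)}dt.\tag{13}$$

**Step 2: reduction to $N^0$.** Put $\varepsilon=\rho-\rho_0$, $r=\rho_0^2$ and $\tilde f_t=2f_t(\rho)-f_t(\rho_1)$. On $T$, the function $f_t$ is comparable to $1/(1+t)$, and its first three derivatives are $O(1/(1+t))$. Taylor's formula shows that $\tilde f_t>0$ for small $\varepsilon_0$, and that uniformly in $t$,
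$$1-\frac{f_t(\rho_0)}{\tilde f_t}=\varepsilon^2\big(c(t)+O(\varepsilon)\big),\qquad c(t)=-\frac{f_t''(\rho_0)}{f_t(\rho_0)}=\frac{2(1+t)(3t-r)}{(1-r)(t+r)^2}.$$
Choose $\varepsilon_0$ so that the $O(\varepsilon)$ term is at most $1/2$ in absolute value. Convexity of $(x,y)\mapsto|x|^2/y$ gives
$$\frac{|\rho N|^2}{f_t(\rho)}\le\frac{|\rho_0N^0|^2}{2\tilde f_t}+\frac{|\rho_1N^1|^2}{2f_t(\rho_1)}.$$
Since $1/f_t(\rho_0)$ is a constant multiple of $t+r$, inequality (13) follows from
$$\int_0^\infty\big(c(t)-\tfrac12\big)\,\kappa(t)\,\frac{dt}{(t+r)^2(1+t)}\ge0,\qquad\kappa(t)=(t+r)^3(1+t)\,\mathbb E|N^0_t|^2.\tag{14}$$

**Step 3: $\kappa$ is nondecreasing.** The Brascamp–Lieb inequality [5] gives $0\le\Gamma^0_u\le I/(1+u)$. Put $s=1/r$ and $\Delta_u=\Gamma^0_u-I/(s+u)$, so that $\Delta_u=rN^0_{ru}$. By (4), the drift of $|\Delta_u|^2$ is at least
$$-2\operatorname{tr}\Big[\Delta_u^2\Big(\Gamma_u^0+\frac I{s+u}\Big)\Big]\ge-2\Big(\frac1{1+u}+\frac1{s+u}\Big)|\Delta_u|^2.$$
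So $(1+u)^2(s+u)^2|\Delta_u|^2$ is a local submartingale. It is bounded on bounded time intervals, hence a submartingale. Thus $(t+r)^2(1+t)^2\,\mathbb E|N^0_t|^2$ is nondecreasing. So is $(t+r)/(1+t)$, and their product is $\kappa$.

**Step 4: proof of (14).** By Step 3, it suffices to check (14) with $\kappa$ replaced by the indicator of $[x,\infty)$, for each $x\ge0$. We have
$$\int_x^\infty\frac{c(t)\,dt}{(t+r)^2(1+t)}=\frac2{1-r}\Big[\frac3{2(x+r)^2}-\frac{4r}{3(x+r)^3}\Big]\ge\frac1{3(x+r)^2},$$
whereas
$$\frac12\int_x^\infty\frac{dt}{(t+r)^2(1+t)}\le\frac1{4(x+r)^2}.\qquad∎$$

**Proof of Theorem D.** For a convex set $C$ with $0$ in its interior, put
$$\gamma_\circ(C)=\min_\xi\int_Ce^{\langle\xi,x\rangle}d\gamma.$$
The minimum exists by coercivity. We use four properties of $\gamma_\circ$.

* We have $\gamma_\circ(C)\le\gamma(C)$, with equality if $C$ is centered.
* For the minimizing $\xi$, the law proportional to $\mathbf 1_Ce^{\langle\xi,x\rangle}d\gamma$ has mean zero and relative entropy $-\log\gamma_\circ(C)$. It is regular, and its density with respect to $\gamma$ is log-concave.
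* By (3), every mean-zero $Z$ with values in $C$ satisfies $D(Z)\ge-\log\gamma_\circ(C)$.
* A change of variables gives $\gamma_\circ(cC)\ge c^n\gamma_\circ(C)$ for $0<c\le1$.

Both $K$ and $L$ contain $0$ in their interiors. Let $K_\lambda=(1-\lambda)K+\lambda L$, and define $\sigma(\lambda)\in(0,1]$ by $\gamma_\circ(K_\lambda)=e^{-nk(\sigma(\lambda))}$. Consider the inclusions
$$K_{\lambda'}\supset\min\Big(\frac{\lambda'}\lambda,\frac{1-\lambda'}{1-\lambda}\Big)K_\lambda,\qquad K_\lambda\supset(1-\lambda)K\cup\lambda L.$$
With the fourth property, they show that $\sigma$ is continuous on $(0,1)$, and that its lower limits at $0$ and $1$ are at least $\rho(K)$ and $\rho(L)$.

If $\sigma=1$ at some point of $(0,1)$, then $K_\lambda=\mathbb R^n$ for all $0<\lambda<1$, and we are done. Otherwise, apply Lemma 5 to the minimizing laws on $K_{\lambda-h}$ and $K_{\lambda+h}$. Their midpoint lies in $K_\lambda$ and has mean zero. Hence
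$$\sigma(\lambda)\ge\tfrac12\big(\sigma(\lambda-h)+\sigma(\lambda+h)\big)$$
for all small $h$. Thus $\sigma$ is concave on $(0,1)$, and
$$\rho(K_\lambda)\ge\sigma(\lambda)\ge(1-\lambda)\rho(K)+\lambda\rho(L).\qquad∎$$

## 6. Proof of Theorem E

For a convex body $C$ with $0$ in its interior, let $h_C$ be its support function and put
$$\Psi(C)=\min_\xi\int_Ce^{\langle\xi,x\rangle}dx.$$
If $C$ has centroid $0$, then $\Psi(C)$ is its volume. We use the following theorem of Liu, Sun and Xiong [16]; it is the concavity of their functional $\mathcal H$.

> If $C_0,C_1$ are convex bodies with $0$ in their interiors, and
> $$C=\{x:\langle x,\theta\rangle\le h_{C_0}(\theta)^{p_0}h_{C_1}(\theta)^{p_1}\text{ for all }\theta\},$$
> then $\Psi(C)\ge\Psi(C_0)^{p_0}\Psi(C_1)^{p_1}$.

The argument adapts the transfer principles of [18, 23] to the non-symmetric setting.

Write the density of $\mu$ as $e^{-V}$, with $V$ convex and lower semicontinuous. The functions $(1-V/m)_+^m$ increase to $e^{-V}$. The corresponding masses and barycenters of $K$ and $L$ converge, and the $\mu$-measure of a translate of a fixed body is continuous in the translation. The claim is also invariant under multiplying the measure by a constant. We may therefore assume that the density $f(x)$ is the volume of the fiber over $x$ of the convex set
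$$\Omega=\{(x,y)\in\mathbb R^n\times\mathbb R^m:\ |y|\le1-V(x)/m\}.$$

The bodies
$$C_0=\big(\Omega\cap(K\times\mathbb R^m)\big)-(b_K,0),\qquad C_1=\big(\Omega\cap(L\times\mathbb R^m)\big)-(b_L,0)$$
have centroid $0$ and volumes $\mu(K)$ and $\mu(L)$. Let $C$ be their combination as above. Put
$$b_t=(1-t)b_K+tb_L,\qquad K_\lambda=(1-\lambda)K+\lambda L,\qquad c=e^{-d(p,\lambda)}\le1.$$

The arithmetic–geometric mean inequality gives
$$C\subset p_0C_0+p_1C_1\subset\Omega-(b_p,0).\tag{15}$$
For $(x,y)\in C$ and $\theta\in\mathbb R^n$, inequality (2) gives
$$\langle cx,\theta\rangle\le c\,h_{K-b_K}(\theta)^{p_0}h_{L-b_L}(\theta)^{p_1}\le h_{K_\lambda-b_\lambda}(\theta).$$
Hence $b_p+cx\in K_\lambda+b_p-b_\lambda$.

Let $(X,Y)$ have the minimizing exponential density on $C$. It has mean zero, and its differential entropy is $\mathsf h(X,Y)=\log\Psi(C)$. By (15), the conditional law of $Y$ given $X$ lives on a set of volume $f(b_p+X)$. So
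$$\log\Psi(C)\le\mathsf h(X)+\mathbb E\log f(b_p+X).$$
Since $\log f$ is concave and $\mathbb EX=0$,
$$\mathbb E\log f(b_p+cX)\ge c\,\mathbb E\log f(b_p+X)+(1-c)\log f(b_p)\ge\mathbb E\log f(b_p+X).$$
Applying the Gibbs inequality to $b_p+cX$, we conclude that
$$
\begin{aligned}
\log\mu(K_\lambda+b_p-b_\lambda)&\ge n\log c+\mathsf h(X)+\mathbb E\log f(b_p+cX)\\
&\ge-n\,d(p,\lambda)+p_0\log\mu(K)+p_1\log\mu(L)=n\log S.
\end{aligned}
$$
Since $b_p-b_\lambda=(p-\lambda)(b_L-b_K)$, this is the stated inequality. Applying it to arbitrary translates of $K$ and $L$ gives the last assertion of the theorem. ∎

We do not know whether Theorem A(2) holds for all log-concave measures, or whether Theorem D holds for all maximal Borel sets. For related questions on other classes of measures, see [19].
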